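\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}

\newcommand{\oo}{\mathscr O}
\newcommand{\M}{\mathfrak M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\rk}{rk}
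\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cone}{cone}

\begin{document}
\title{Stable pairs and strange duality without orthogonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a derived strange duality theorem on every rational surface. It holds in all ranks and all cohomological degrees, and the two Chern characters need not be orthogonal. When their Euler pairing is $k\geq0$, it is a duality between two perfect complexes on the $k$-th power of the surface, which play the role of conformal blocks. The complexes come from moduli stacks of objects with phases in complementary intervals. We identify the duality with Serre duality on a moduli space of stable pairs, and show that the complexes determine the descendent invariants of that space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Strange duality on a curve was proved by counting points of Grassmannians and Quot schemes \cite{Bel,MO}. It belongs to a larger statement, the rank-level duality of conformal blocks \cite{NT,Oud}. There the tensor product of the two bundles may have nonzero Euler characteristic, and marked points make up the difference.

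On a surface, Le Potier \cite{LP} proposed a duality for orthogonal classes. Special cases are proved in \cite{Dan,Abe,GY,Yua}, among other places. Lin \cite{Lin} constructed moduli spaces of stable pairs
\[\alpha:E_0\to E\]
with $E_0$ fixed, and suggested using them as Quot schemes are used on curves. This approach was pursued for quotients of rank one in \cite{BGJ,GL}. It has two difficult steps. One must find $E_0$ for which the space of pairs is finite and reduced, and one must show that its length is the dimension of a space of theta functions.

We replace both steps by statements about coherent cohomology on the derived space of pairs. These hold when the space is obstructed, and when its virtual dimension is positive. In the second case they give a rank-level duality with marked points on a surface.

We work over $\mathbb C$. Let $X$ be a smooth projective rational surface with canonical class $K$, and let $H$ be an ample class with $K\cdot H<0$. Every rational surface has such a class. For a $\mathbb Q$-divisor $D$ and $t>0$ with $t^2\in\mathbb Q$, let $\sigma=\sigma_{D,t}=(Z,\cP)$ be the Bridgeland stability condition with
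\[Z=-\int_X e^{-D-itH}\ch .\]
Write $\phi(\,\cdot\,)$ for phases. A phase is \emph{rational} if its ray contains the central charge of a class in $K(X)$. Fix a $\sigma$-semistable object $E_0$ of phase $\phi$ and a rational phase $\psi\in(\phi,\phi+1)$. Put
\[\cA=\cP(\psi-1,\psi],\qquad \cF=\cP(\psi-1,\phi],\qquad \cT=\cP[\phi,\psi].\]
We call $(\sigma,\psi,E_0)$ \emph{admissible} if
\begin{equation}\label{adm}
\begin{gathered}
\Ext^{\geq3}(\cT,\cT)=\Ext^{\geq3}(\cF,\cF)=0,\\
\Ext^{\geq2}(E_0,\cT)=\Ext^{\geq2}(\cF,E_0)=0.
\end{gathered}
\end{equation}
Theorem~\ref{existence} below produces admissible data from any slope-stable sheaf.

Choose any decomposition
\[[E_0]=w+v\quad\text{in }K(X),\qquad\text{and let}\quad k=\chi(w,v).\]
Let $\M_\cT(v)$ and $\M_\cF(w)$ be the derived stacks of objects $E\in\cT$ of class $v$ and $F\in\cF$ of class $w$. They are of finite type, and carry the determinant line bundles
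\[L=\det\RHom(w,E)^{-1},\qquad L'=\det\RHom(F,v)^{-1}.\]
A \emph{stable pair} is a surjection $\alpha:E_0\to E$ in $\cA$. The stable pairs of class $v$ form a proper quasi-smooth derived algebraic space $S$ of virtual dimension $k$. It maps to both stacks, by $E$ and by $F=\ker\alpha$. The parameter $\psi$ takes the place of Lin's parameter $\delta$.

For $k\geq0$, define complexes on $X^k$ by
\[\cV=Rp_*\big(L\otimes E^{\boxtimes k}\big),\qquad
\cW=Rp_*\big(L'\otimes (F^\vee)^{\boxtimes k}\big),\]
where $p$ is the projection from $\M_\cT(v)\times X^k$ or from $\M_\cF(w)\times X^k$. With $\cK=\RHom(F,E)$, we have
\begin{equation}\label{kunneth}
H^0(X^k,\cW\otimes\cV)=H^0\big(\M_\cF(w)\times\M_\cT(v),\ \det\cK^{-1}\otimes\cK^{\otimes k}\big).
\end{equation}
Wherever $\Ext^{\geq2}(F,E)=0$, the complex $\cK$ has two terms, and the maximal minors of its differential give a section $\theta$ of $\det\cK^{-1}\otimes\cK^{\otimes k}$. For $k=0$ it is the usual theta function. We will see that $\theta$ is always defined on $S\times S$.

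\begin{thm}[Strange Duality]\label{main}
Suppose $(\sigma,\psi,E_0)$ is admissible, $[E_0]=w+v$, and $k=\chi(w,v)\geq0$. Then $\cV$ and $\cW$ are perfect. There is a unique class $\Theta$ in \eqref{kunneth} whose pullback to $S\times S$ is $\theta$, and it induces an isomorphism
\[\cW^\vee\xrightarrow{\ \sim\ }\cV\quad\text{in }D^b(X^k).\]
In particular, if $k=0$, then for all $i$,
\[H^{-i}(\M_\cF(w),L')^\vee\cong H^i(\M_\cT(v),L).\]
\end{thm}

\begin{thm}[Existence of Admissible Data]\label{existence}
Let $E_0$ be a slope-stable torsion free sheaf, or a sum of copies of one. Suppose $D\cdot H<\mu(E_0)+K\cdot H$.
\begin{enumerate}[(i)]
\item For $t\gg0$, the triple $(\sigma_{D,t},1,E_0)$ is admissible.
\item Suppose $\rk w>0$, $\rk v\geq0$ and $D\cdot H<\mu(w)<\mu(E_0)$. For $t\gg0$, every rational $\psi$ with
\[\phi(v)\leq\psi<\phi(w)+1\]
is admissible. If $D-K/2$ is a multiple of $H$, then for $\psi=\phi(v)$ the stack $\M_\cT(v)$ is the stack of Gieseker semistable sheaves of class $v$. The same holds for $\M_\cF(w)$ when $\psi$ is close to $\phi(w)+1$.
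\end{enumerate}
If $X$ is del Pezzo and $H=-K$, then for arbitrary $D$ and $t$, every triple $(\sigma,\psi,E_0)$ with $E_0$ a semistable object of phase $\phi\notin\mathbb Z$ is admissible. In this case $\theta$ is defined everywhere and $\Theta=\theta$.
\end{thm}

Thus Theorem~\ref{main} applies whenever $\chi(w,v)\geq0$ and $v+w$ is the class of a slope-stable sheaf. Nothing is assumed general, and there is no largeness assumption on the ranks or discriminants. For $k=0$, part (ii) describes every cohomology group of $L$ on the Gieseker moduli space by theta functions. We stress one limitation. Either stack can be made the Gieseker stack by a choice of $\psi$, but in general not both at once. So Theorem~\ref{main} does not assert Le Potier's conjecture in its original form.

The main step is a Borel--Weil theorem for stable pairs. It also holds in higher dimension, for the spaces of \cite{Lin,Wan} with $\delta$ a small positive constant. We refer to the following situation as the \emph{Gieseker case}. The variety $X$ is smooth and projective of any dimension, with a full exceptional collection. The category $\cT$ consists of the semistable sheaves with the reduced Hilbert polynomial of $v$, and $E_0$ is a coherent sheaf. We assume that $\Ext^{\geq3}(\cT,\cT)=0$, and that $\Ext^{\geq2}(E_0,E)=0$ for $E\in\M_\cT(v)$. The space $S$ parametrizes $\delta$-stable pairs of class $v$, and $w$, $k$, $L$ are defined as before.

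\begin{thm}[Borel--Weil and Descendents]\label{BW}
Suppose that $(\sigma,\psi,E_0)$ is admissible, or that we are in the Gieseker case. Let $\xi_i=\RHom(G_i,E)$ with $G_i\in D^b(X)$.
\begin{enumerate}[(i)]
\item For $j\geq0$ and $P=\xi_1\otimes\dots\otimes\xi_j$,
\[\RG(S,L\otimes P)\cong\RG\big(\M_\cT(v),\ L\otimes P\otimes\Sym^{j-k}\RHom(E_0,E)^\vee\big).\]
In particular, the left side is zero for $j<k$. For $j=k$, pullback from $\M_\cT(v)$ to $S$ is an isomorphism on cohomology.
\item Let $m_1+\dots+m_l=k$ with $m_i\geq1$. Let $\gamma$ permute the factors of each $\xi_i^{\otimes m_i}$ cyclically. Then
\[\int_{[S]^{\rm vir}}\prod_i m_i!\,\ch_{m_i}(\xi_i)
=\operatorname{str}\Big(\gamma\ \Big|\ \RG\big(\M_\cT(v),L\otimes\textstyle\bigotimes_i\xi_i^{\otimes m_i}\big)\Big).\]
\end{enumerate}
\end{thm}

So $\cV$, with its action of the symmetric group, determines all descendent invariants of $S$. On curves, the model for (ii) is the equality of Verlinde numbers and Quot scheme intersection numbers in \cite{MO}. For Hilbert schemes of points and $k=0$, it is a form of the Segre--Verlinde correspondence \cite{GL,GM}. Borel--Weil theorems for other tautological bundles, on Quot schemes of curves, are proved in \cite{MOS,MN,GLS}.

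Several ideas in the proofs come from earlier work. Removing unstable strata by local cohomology is Teleman's method \cite{Tel}, extended to derived stacks by Halpern-Leistner \cite{HL}. Their weight inequalities need not hold for our strata, and we use a vanishing theorem instead (Proposition~\ref{acyclic}). We prove it by describing a diagonal as a zero locus, in the manner of \cite{ES,McN}. The relation between $\theta$ and Serre duality is a global form of the Bezoutian of Scheja and Storch \cite{SS}. For the relation between stable pairs and Quot spaces in tilted hearts, see \cite{Rot}.

Section~\ref{basic} collects preliminaries and stratifies the stack of pairs. Section~\ref{diagonal} treats the diagonal of $S$, and Section~\ref{vanishing} proves the vanishing theorem. Theorems~\ref{BW} and \ref{main} are proved in Section~\ref{duality}, and Theorem~\ref{existence} in Section~\ref{surfaces}. Section~\ref{examples} gives examples.

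\section{Basic properties of stable pairs}\label{basic}

Throughout, $X$ is a smooth projective variety with a full exceptional collection $A_1,\dots,A_N$. Rational surfaces have such collections \cite{Orl}.

\subsection{Preliminaries on derived stacks}

Stacks and functors are derived. For families $F,E$ on $X$ over a base, $\RHom(F,E)$ denotes the relative Hom complex on the base. It is perfect. The stack of objects of $D^b(X)$ has tangent complex $\RHom(E,E)[1]$ by \cite{TV}, so it is quasi-smooth where $\Ext^{\geq3}(E,E)=0$. The dualizing complex of a quasi-smooth stack with tangent complex $T$ is $\det T^{-1}[\rk T]$. For determinants of perfect complexes on derived stacks, see \cite{STV}.

Except for two universal stacks in Section~\ref{diagonal}, our stacks are of finite type with affine stabilizers. On such stacks $\RG$ commutes with colimits, and satisfies base change and the K\"unneth formula \cite{DG}.

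For a perfect complex $C$ of amplitude in $[-1,1]$, let $\pi:\Tot(C)\to Y$ be the stack of its sections. The map $\pi$ is quasi-smooth, and $\pi_*\oo=\Sym C^\vee$.

For $c\in K(X)$, put
\[\lambda(c,E)=\det\RHom(c,E),\qquad \lambda(E,c)=\det\RHom(E,c).\]
These are defined by linearity from the basis $[A_i]$.

\begin{lem}\label{box}
If $F$ and $E$ are families of classes $w$ and $v$, then
\[\det\RHom(F,E)\cong\lambda(F,v)\otimes\lambda(w,E).\]
\end{lem}
\begin{proof}
The exceptional collection gives a functorial filtration of $F$ with factors $A_i\boxtimes R_i$, where $R_i$ is perfect on the base. Likewise $E$ has factors $A_j\boxtimes R'_j$. Both sides are isomorphic to
\[\bigotimes_{i,j}\Big((\det R_i)^{-\rk R'_j}\otimes(\det R'_j)^{\rk R_i}\Big)^{\chi(A_i,A_j)}.\qedhere\]
\end{proof}

We fix this isomorphism. Together with the K\"unneth formula it gives \eqref{kunneth}.

\begin{customthm}{GR}\label{GR}
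Let $i:\Sigma\to Y$ be a closed immersion of quasi-smooth stacks, with normal complex $N=\cone(T_\Sigma\to i^*T_Y)$. For $G$ perfect on $Y$, the local cohomology $\RG_\Sigma(Y,G)$ has an exhaustive increasing filtration with factors
\[\RG(\Sigma,\ i^*G\otimes\det N\otimes\Sym^jN)[-\rk N],\qquad j\geq0.\]
\end{customthm}

This is the filtration of the dualizing complex of a formal completion by infinitesimal neighborhoods \cite[Ch.~9, \S5]{GR}, whose factors are $i_*(\omega_\Sigma\otimes\Sym^jN)$. We have tensored it with $G\otimes\omega_Y^{-1}$.

\subsection{Preliminaries on stability}

On a surface, the heart $\cP(0,1]$ of $\sigma_{D,t}$ is the tilt of ${\rm Coh}(X)$ at the slope $D\cdot H$. The stability conditions $\sigma_{D,t}$ satisfy the support property, and vary continuously with real $D$ and $t$; see \cite[\S6]{MS}. For $E,E'\in\cP(0,1]$ we have
\[\Ext^3(E,E')^\vee=\Hom\big(\mathcal H^0(E'),\mathcal H^{-1}(E)\otimes K\big)=0,\]
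because $K\cdot H<0$. So $\Ext^{\geq3}$ vanishes on this heart.

A \emph{slice} is a category $\cC=\cP(I)$, with $I$ an interval of length less than $1$, or the category of Gieseker semistable sheaves with a fixed reduced Hilbert polynomial. We only consider slices on which $\Ext^{\geq3}$ vanishes. A slice is \emph{semistable} if $I$ is a point, or if it is of the second kind. A semistable slice is abelian of finite length. We use the following known facts.

\begin{enumerate}[(F1)]
\item The stack $\M_\cC(v)$ is open in the stack of objects, and of finite type. There are finitely many decompositions $v=a+b$ with $\M_\cC(a)$ and $\M_\cC(b)$ nonempty \cite{Tod,PT}.
\item The stack $\M_\cC(v)$ has a finite Harder--Narasimhan stratification. In a suitable order, each stack of filtrations is closed in the complement of the earlier ones. If $\cC$ is semistable, the classical truncation of $\M_\cC(v)$ has a proper good moduli space \cite[\S7]{AHLH}.
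\item For a family of objects of $\cP(\psi-1,\psi]$ with $\psi$ rational, the relative Quot functor is an algebraic space, locally of finite presentation, which satisfies the valuative criterion of properness \cite[\S11]{BLMNPS}. By (F1), its part of a fixed class is proper if the quotients, or the kernels, all lie in a slice.
\item Fix a class $b$ with ${\rm Im}\,Z(b)>0$. The walls for $b$ on the ray $\{\sigma_{D,t}\}_{t>0}$ are locally finite and bounded above. They occur at rational $t^2$. If $\rk b\geq0$ and $t\gg0$, the semistable objects are sheaves \cite{LQ}. If moreover $D-K/2$ is a multiple of $H$, they are the Gieseker semistable sheaves \cite[\S6]{MS}.
\item The functor $\mathbb D=(\,\cdot\,)^\vee[1]$ exchanges the $\sigma_{D,t}$-semistable objects of phase $\vartheta\in(0,1)$ with the $\sigma_{-D,t}$-semistable objects of phase $1-\vartheta$ \cite{Mar}.
\end{enumerate}

We also use a standard consequence of the support property \cite{Tod}. Given $b$ and $\sigma$, for $\sigma'$ near $\sigma$ the stack of $\sigma$-semistable objects of class $b$ is a finite union of entire $\sigma'$-Harder--Narasimhan strata. It contains the $\sigma'$-semistable stratum, and all the factors are $\sigma$-semistable of the same phase.

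\subsection{Acyclic stacks}

A \emph{monomial} in a family $E$ is a complex
\[P(E)=\RHom(G_1,E)\otimes\dots\otimes\RHom(G_j,E),\qquad G_i\in D^b(X),\ j\geq0.\]

\begin{defn}
A finite type open substack $\mathfrak U$ of the stack of objects $B$ of class $b$ is {\rm acyclic} if
\[\RG(\mathfrak U,\lambda(b,B)\otimes P(B))=0\]
for every monomial $P$. It is {\rm coacyclic} if $\RG(\mathfrak U,\lambda(B,b)\otimes P(B)^\vee)=0$ for every $P$.
\end{defn}

Both properties are invariant under shifts. By Serre duality on $X$, the functor $\mathbb D$ exchanges them.

\begin{lem}\label{stratum}
Let $\mathfrak U$ be acyclic of class $b$. Let $Y'$ be a stack with families $A$ and $A'$, the second of class $a'$. Let
\[\Sigma=\Tot(\RHom(B,A)[1])\longrightarrow Y'\times\mathfrak U\]
be the stack of triangles $A\to E\to B$, where $\RHom(B,A)$ has amplitude in $[0,2]$. Suppose $\Sigma\to Y$ is a closed immersion of quasi-smooth stacks, $E$ extends to $Y$, and the normal complex is filtered by $\RHom(A',B)$ and complexes pulled back from $Y'$. Then for every monomial $P$,
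\[\RG_\Sigma\big(Y,\lambda(b-a',E)\otimes P(E)\big)=0.\]
\end{lem}
\begin{proof}
Apply Theorem~\ref{GR}. By Lemma~\ref{box}, the line bundle $\lambda(b-a',E)\otimes\det N$ is the product of $\lambda(b,B)$ and a line bundle from $Y'$.

Consider the complexes on $Y'\times\mathfrak U$ built from products $G\boxtimes P'(B)$, with $G$ perfect and $P'$ a monomial, by shifts, cones, direct sums and summands. They are closed under tensor products, and hence under symmetric powers. Filtering $A$ and $A'$ as in Lemma~\ref{box}, we see that they include $\RHom(A',B)$ and
\[\RHom(B,A)^\vee=\RHom(A,B\otimes K)[\dim X].\]
So they include $\pi_*\oo_\Sigma$. The complex $P(E)\otimes\Sym^jN$ is filtered by pullbacks of complexes of this kind, so its pushforward is also of this kind. After twisting by $\lambda(b,B)$, all of them have zero cohomology by the K\"unneth formula.
\end{proof}

Applying $\mathbb D$ gives a dual lemma. There $\mathfrak U$ is coacyclic, $B$ is the subobject, the normal complex involves $\RHom(B,A')$, and the conclusion concerns $\lambda(E,b-a')\otimes P(E)^\vee$.

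\begin{lem}\label{HN}
Let $\Sigma$ be a Harder--Narasimhan stratum of objects of class $v$ in a slice, closed in an open substack $Y$. If the semistable stack of its last factor is acyclic, then $\RG_\Sigma(Y,\lambda(v,E)\otimes P(E))=0$ for all $P$. Dually, if the stack of its first factor is coacyclic, then $\RG_\Sigma(Y,\lambda(E,v)\otimes P(E)^\vee)=0$.
\end{lem}
\begin{proof}
Let $B$ be the last factor, of class $b$, and let $Y'$ parametrize the filtered kernel $A$ of $E\to B$. The normal complex is filtered by the complexes $\RHom(B_i,B_j)[1]$, $i<j$, of the factors. Apply Lemma~\ref{stratum} with $A'=A[-1]$, for which $b-a'=v$.
\end{proof}

\subsection{Stable pairs}\label{pairs}

We treat two situations together.
\begin{enumerate}[(a)]
\item $\cT=\cA$ is a semistable slice, and $E_0\in D^b(X)$.
\item $\cT=\cP[\phi,\psi]\subset\cA=\cP(\psi-1,\psi]$ with $\psi$ rational, and $E_0\in\cP(\phi)$.
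\end{enumerate}
In both, we assume that $\RHom(E_0,E)$ has amplitude in $[0,1]$ on $\M_\cT(v)$. The same then holds for the two ends of any exact sequence $0\to A\to E\to B\to0$ in $\cT$, since $A\oplus B\in\M_\cT(v)$. Put $w=[E_0]-v$, $k=\chi(w,v)$ and $L=\lambda(-w,E)$.

The stack of all pairs $(E,\alpha)$ is
\[Y=\Tot(\RHom(E_0,E))\longrightarrow\M_\cT(v).\]
It is quasi-smooth. Its tangent complex is $\RHom(F,E)$, where $F=\cone(\alpha)[-1]$ is the complex $I^\bullet$ of \cite{Lin}.

\begin{defn}
A pair is {\rm stable} if no nonzero quotient of $E$ in $\cA$ kills $\alpha$. The locus of stable pairs is denoted $S=S(v)\subset Y$.
\end{defn}

In case (b), $S$ is the Quot space of $E_0$, which is proper by (F3). In the Gieseker case, the definition agrees with $\delta$-stability for a small constant $\delta>0$. Then $S$ has projective classical truncation, by \cite{Lin,Wan}.

Every pair has a smallest subobject $A\subset E$ through which $\alpha$ factors. In case (b) it is the image of $\alpha$. In case (a) it exists because $\Hom(E_0,-)$ is left exact on subquotients of $E$. Both $A$ and $E/A$ lie in $\cT$, and $(A,\alpha)$ is stable. Left exactness also shows that
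\begin{equation}\label{inj}
\Hom(A,B)\longrightarrow\Hom(E_0,B)\quad\text{is injective}
\end{equation}
whenever $(A,\alpha)$ is stable and $B$ is a summand of an object of $\M_\cT(v)$.

Let $\Lambda$ be the finite set of classes $b\neq0$ such that $\M_\cT(b)$ and $\M_\cT(v-b)$ are nonempty. Order it totally, so that $b'>b$ whenever $b'-b$ is the class of a nonzero object of $\cA$.

\begin{prop}\label{strat}
The locus $S$ is open, and is an algebraic space. Its complement is the union of strata $\Sigma_b$, $b\in\Lambda$, on which $[E/A]=b$. Each $\Sigma_b$ is closed in the open substack $Y_{\leq b}=Y\setminus\bigcup_{b'>b}\Sigma_{b'}$. If $\M_\cT(b)$ is acyclic, then for every monomial $P$,
\[\RG_{\Sigma_b}(Y_{\leq b},L\otimes P(E))=0.\]
\end{prop}
\begin{proof}
Let $R_b$ be the classical space of quotients $E\to B$ of class $b$ which kill $\alpha$. It is closed in a relative Quot space, so it is proper over $Y$. (In case (a), a quotient of class $b$ in the ambient heart, or in ${\rm Coh}(X)$, is automatically semistable.) Any such $B$ is a quotient of $E/A$. Hence $Y_{\leq b}$ is the complement of the images of the $R_{b'}$ with $b'>b$, and $S$ is the complement of all the images. So these loci are open. Stable pairs have no automorphisms, by \eqref{inj}.

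Over $Y_{\leq b}$, the only possible point of $R_b$ is $B=E/A$. The relative tangent space there is the kernel of \eqref{inj}, which is zero. So $R_b$ is a closed substack over $Y_{\leq b}$. It is the truncation of the quasi-smooth stack
\[\Sigma_b=\Tot(\RHom(B,A)[1])\longrightarrow S(v-b)\times\M_\cT(b).\]
The normal complex of $\Sigma_b$ is
\[\cone\big(\RHom(A,B)\to\RHom(E_0,B)\big)=\RHom(A',B),\]
where $A'=\cone(E_0\to A)[-1]$. Its class is $a'=w+b$, so $\lambda(b-a',E)=L$. Now apply Lemma~\ref{stratum}.
\end{proof}

\section{The diagonal of the space of pairs}\label{diagonal}

\subsection{Constructions}

Let $\mathfrak P$ be the stack of perfect complexes $\cK$ of amplitude in $[0,1]$ and rank $k$. It is a smooth higher Artin stack, with an atlas by spaces of matrices \cite{TV}.

Suppose first that $k\geq0$. The locus where $\cK$ is a vector bundle is a dense open substack $B{\rm GL}_k$. On it, $\det\cK^{-1}\otimes\cK^{\otimes k}$ has a one-dimensional space of sections, spanned by antisymmetrization. By Cramer's rule, this section extends to a section $\theta$ on $\mathfrak P$. The complex $\cK^{\otimes k}$ is locally a complex of vector bundles in degrees $\geq0$, so its sections are determined on a dense open substack. Thus
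\begin{equation}\label{line}
H^0(\mathfrak P,\det\cK^{-1}\otimes\cK^{\otimes k})=\mathbb C\,\theta.
\end{equation}
On any other base, we define $\theta$ by pullback.

Now let $k$ be arbitrary. Let $\mathfrak T=\Tot(\cK)$ over $\mathfrak P$, with zero section $i$. Since $\mathfrak T\to\mathfrak P$ is quasi-smooth, $i^!\oo=\det\cK[-k]$. The trace of Grothendieck duality is therefore a map $i_*\oo\to\det\cK^{-1}[k]$.

A complex $\cK$ of this kind on a stack $T$, together with a section $s$, is the same as a map $T\to\mathfrak T$. Let $i:T_0\to T$ be the zero locus of $s$. Pulling back the trace gives
\[\tau:i_*\oo_{T_0}\longrightarrow\det\cK^{-1}[k].\]
Put $C=\cone(s:\oo\to\cK)$. On $T_0$ we have $C=\cK\oplus\oo[1]$, so $C[-1]$ has a canonical section $e$ there.

\begin{lem}\label{trace}
\begin{enumerate}[(i)]
\item If $T$ and $T_0$ are quasi-smooth algebraic spaces, then $\tau$ is the Grothendieck trace of $i$, up to a unit on $T_0$.
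\item If $k\geq0$, there is a constant $c$ such that $\tau(e^{\otimes k})\in H^0(T,\det\cK^{-1}\otimes C^{\otimes k})$ is the image of $c\,\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We must show that the induced map $\det\cK[-k]|_{T_0}\to i^!\oo_T$ is an isomorphism. This is local, so we may replace $\mathfrak P$ by a space of matrices $M$. The cotangent complex of $T\to\mathfrak T$ restricts on $T_0$ to that of $T_0\to M$, which has amplitude in $[-1,0]$. So $T\to\mathfrak T$ is quasi-smooth near $T_0$, and has finite Tor dimension there. The formation of $R\mathcal Hom(i_*\oo,\oo)$ commutes with such a base change.

(ii) It suffices to treat $T=\mathfrak T$. The cone of $\cK^{\otimes k}\to C^{\otimes k}$ is filtered by shifts of $\cK^{\otimes j}$ with $j<k$. Scalar automorphisms of $\cK$ act on
\[\det\cK^{-1}\otimes\cK^{\otimes j}\otimes\Sym^m\cK^\vee\]
with weight $j-k-m$. A complex of nonzero weight has no cohomology on $\mathfrak P$, so only $j=k$ and $m=0$ contribute. Hence $H^0(\mathfrak T,\det\cK^{-1}\otimes C^{\otimes k})$ is the line \eqref{line}.
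\end{proof}

\subsection{The diagonal}

We return to \S\ref{pairs}, and assume that $S$ is proper. On $S\times Y$, use subscripts for the two factors and put
\[\cK=\RHom(F_1,E_2),\qquad s:F_1\to E_0\to E_2.\]
There is a triangle
\begin{equation}\label{tri}
\RHom(E_1,E_2)\to\RHom(E_0,E_2)\to\cK\to\RHom(E_1,E_2)[1].
\end{equation}
By \eqref{inj} and the vanishing of $\Ext^{\geq3}$ on $\cT$, the complex $\cK$ has amplitude in $[0,1]$. Its rank is $k$.

The zero locus $T_0$ of $s$ parametrizes morphisms $f:E_1\to E_2$ with $f\alpha_1=\alpha_2$. If $\alpha_2$ is stable, then $f$ is surjective. It is then an isomorphism, since $[E_1]=[E_2]$. Therefore
\[T_0\cap(S\times S)=\Delta,\]
the derived diagonal of $S$.

By Lemma~\ref{box}, $\det\cK^{-1}=L'\boxtimes L$ with $L'=\lambda(F,-v)$. Restricting to the diagonal gives
\begin{equation}\label{omega}
\omega_S=L'\otimes L[k].
\end{equation}
For $G$ perfect on $S$, the complexes $\RG(S,L'\otimes G^\vee)[k]$ and $\RG(S,L\otimes G)$ are therefore Serre dual. The copairing of this duality is the image of ${\rm id}_G$ under the trace of $\Delta$. By Lemma~\ref{trace}(i), we conclude that
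\begin{equation}\label{copair}
\tau({\rm id}_G)\in H^0\big(\RG(S,L'\otimes G^\vee)[k]\otimes\RG(S,L\otimes G)\big)\quad\text{is nondegenerate.}
\end{equation}
The same holds relative to $X^k$, for $G$ perfect on $S\times X^k$.

\begin{prop}\label{onto}
If $S$ is proper, then for every monomial $P$ the restriction
\[H^*(Y,L\otimes P(E))\longrightarrow H^*(S,L\otimes P(E))\]
is surjective.
\end{prop}
\begin{proof}
The morphism $f$ gives a section $P(f)$ of $P(E_1)^\vee\otimes P(E_2)$ on $T_0$, which is the identity on $\Delta$. So $\tau(P(f))$ extends the class \eqref{copair}, for $G=P(E)$, from $S\times S$ to $S\times Y$. By the K\"unneth formula, the isomorphism onto $\RG(S,L\otimes P(E))$ defined by \eqref{copair} factors through $\RG(Y,L\otimes P(E))$.
\end{proof}

\section{The vanishing theorem}\label{vanishing}

We apply Proposition~\ref{onto} to an object $E_0$ of class zero.

\begin{lem}\label{key}
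Let $\cC$ be a semistable slice, and $b\neq0$. Suppose there is $G\in D^b(X)$ such that $\RHom(G,B)$ is nonzero and concentrated in degree $0$, for every nonzero summand $B$ of an object of $\M_\cC(b)$. Then $\M_\cC(b)$ is acyclic.
\end{lem}
\begin{proof}
Let $W=\RHom(G,E)$, a vector bundle on $\M=\M_\cC(b)$. We use induction on its rank $n$. Apply \S\ref{pairs}(a) with
\[v=b,\qquad E_0=G\oplus G[1].\]
Then $w=-b$, $L=\lambda(b,E)$, and $Y=\Tot(W\oplus W[-1])$.

We first check that $S$ is proper. The truncation of $Y$ is the total space of $W$ over the truncation of $\M$. \'Etale locally over the good moduli space $M$, it is the quotient of an affine scheme by a reductive group \cite{AHR}. Apply the Hilbert--Mumford criterion to the linearization $\det W$. A one-parameter degeneration of $(E,\alpha)$ is a decreasing $\mathbb Z$-filtration $E^{\geq i}$ of $E$ in $\cC$ with $\alpha\in\Hom(G,E^{\geq0})$. Its weight is
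\[\sum_i i\,\dim\Hom(G,{\rm gr}^iE).\]
If the pair is stable, then $E^{\geq0}=E$, and every nontrivial filtration has positive weight. Otherwise, put $A$ in degree $0$ and $E/A$ in degree $-1$ to get a negative weight. So the GIT semistable and stable loci both equal $S$. Scalars act on $W$ with weight $1$, so the invariant functions all come from $M$. Hence the truncation of $S$ is proper over $M$, which is proper by (F2).

The largest element of $\Lambda$ is $b$, and its stratum is the zero section. Let $Y^\circ$ be its complement. Every other $b'\in\Lambda$ satisfies the hypothesis of the lemma, with smaller $n$. By induction and Proposition~\ref{strat},
\[\RG(Y^\circ,L\otimes P)=\RG(S,L\otimes P).\]
So by Proposition~\ref{onto}, the map
\begin{equation}\label{zero}
H^*_{\Sigma_b}(Y,L\otimes P)\longrightarrow H^*(Y,L\otimes P)
\end{equation}
is injective.

On the other hand, push forward to $\M$. The map \eqref{zero} is obtained from
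\[\det W\otimes\Sym W[-n]\longrightarrow\Sym W^\vee\]
by tensoring with $L\otimes P\otimes\bigoplus_i\bigwedge^iW^\vee[i]$ and taking cohomology. Here the source is the local cohomology of $\Tot(W)$ along its zero section. The displayed map is equivariant for scaling the fibers of $W$, and its two sides have no weight in common. So it is zero.

Thus \eqref{zero} is both injective and zero, and its source vanishes. The summand of the source with $\Sym^0W$ and $i=n$ is $H^*(\M,\lambda(b,E)\otimes P)$.
\end{proof}

\begin{prop}[Vanishing]\label{acyclic}
Let $\cC$ be a slice, and $b\neq0$. Then $\M_\cC(b)$ is acyclic. If $\cC=\cP(I)$, it is also coacyclic.
\end{prop}
\begin{proof}
Suppose first that $\cC$ is semistable. If the objects of $\M_\cC(b)$ are sheaves, Lemma~\ref{key} applies with $G=\oo(-m)$, $m\gg0$. This covers Gieseker slices and zero-dimensional sheaves. If $X$ is a surface and the objects are $\mathbb DE$ for sheaves $E$, the lemma applies with $G=\mathbb D(K(-m)[2])$, because
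\[\RHom(G,\mathbb DE)=H^0(E(m))^\vee.\]

Next let ${\rm Im}\,Z(b)>0$, and write $\M_t(b)$ for the $\sigma_{D,t}$-semistable stack. By (F4), (F5) and the previous paragraph, $\M_t(b)$ is acyclic for $t\gg0$. We prove it for all $t$ with $t^2$ rational, by induction on $H\cdot\ch_1^D(b)$. This quantity takes values in a discrete set.

Let $t_0$ be a wall, and let $t$ be close to it. Then $\M_{t_0}(b)$ is the union of $\M_t(b)$ and finitely many Harder--Narasimhan strata. Their factors have smaller, positive values of $H\cdot\ch_1^D$. By induction and Lemma~\ref{HN}, the stack $\M_{t_0}(b)$ is acyclic if and only if $\M_t(b)$ is. There are finitely many walls above a given $t$, so every $\M_t(b)$ is acyclic. Applying this to $-D$ and using (F5), we see that every $\M_t(b)$ is coacyclic.

Now consider $\cP(1)$. Its objects of rank zero are the zero-dimensional sheaves. Their stacks are acyclic, and also coacyclic, since $\mathbb D[1]$ preserves them. For any other class, replace $D$ by $D+\epsilon H$ with $\epsilon$ small and rational. The stack becomes a finite union of Harder--Narasimhan strata for the new stability condition. Each factor lies in $\cP(1)$. It is either zero-dimensional, or has nonzero rank and hence a non-real central charge. So Lemma~\ref{HN} applies to every stratum.

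We have now treated all semistable stacks, up to shift. The case of a general interval $I$ follows from (F2) and Lemma~\ref{HN}.
\end{proof}

\section{Cohomology of stable pairs and duality}\label{duality}

\begin{proof}[Proof of Theorem~\ref{BW}]
(i) By Propositions~\ref{strat} and \ref{acyclic},
\[\RG(S,L\otimes P)=\RG(Y,L\otimes P)=\bigoplus_{m\geq0}\RG\big(\M_\cT(v),L\otimes P\otimes\Sym^m\RHom(E_0,E)^\vee\big).\]
Scalar automorphisms of $E$ act on the $m$-th complex with weight $j-k-m$. So only $m=j-k$ contributes.

(ii) For $j\geq1$, let $\Psi^j$ multiply $\ch_p$ by $j^p$, and let $\Psi^0\ch$ be the rank. The trace of a $j$-cycle on $\xi^{\otimes j}$ is the $j$-th Adams operation of $\xi$, with Chern character $\Psi^j\ch(\xi)$. Put
\[I(j_1,\dots,j_l)=\int_{[S]^{\rm vir}}\ch(L)\,{\rm td}(T_S)\prod_i\Psi^{j_i}\ch(\xi_i).\]
By virtual Riemann--Roch \cite{FG,Kha}, this is the supertrace of a product of cycles on $\RG(S,L\otimes\bigotimes\xi_i^{\otimes j_i})$, multiplied by the ranks of the $\xi_i$ with $j_i=0$. By (i), it vanishes when $\sum j_i<k$, and $I(m_1,\dots,m_l)$ is the supertrace in the statement. So in $I(m_1,\dots,m_l)$ we may replace each $\Psi^m\ch(\xi)$ by
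\[\sum_{j=0}^m(-1)^{m-j}\binom mj\Psi^j\ch(\xi)=m!\,\ch_m(\xi)+\text{terms of higher degree}.\]
Since $[S]^{\rm vir}$ has dimension $k=\sum m_i$, only the leading terms contribute.
\end{proof}

For the duality we need the same statement for the kernel.

\begin{prop}\label{kernel}
Let $(\sigma,\psi,E_0)$ be admissible, and let $P$ be a monomial with $j$ factors. Then $\RG(S,L'\otimes P(F)^\vee)=0$ for $j<k$. For $j=k$, pullback gives
\[\RG(\M_\cF(w),L'\otimes P(F)^\vee)\cong\RG(S,L'\otimes P(F)^\vee).\]
\end{prop}
\begin{proof}
By \eqref{adm}, the stack $\widetilde Y=\Tot(\RHom(F,E_0))$ over $\M_\cF(w)$ is quasi-smooth. Subobjects of $E_0$ in $\cA$ lie in $\cF$, and quotients lie in $\cT$. So $S$ is the locus in $\widetilde Y$ where $F\to E_0$ is injective.

At a point of $\widetilde Y$, the kernel $B$ and the image $A$ both lie in $\cF$. Stratify by the class $b$ of $B$, ordered as before. The space of subobjects of $F$ of class $b$ which map to zero is proper over $\widetilde Y$, by (F3). After the larger strata are removed, it is a closed substack, because $\Hom(B,A)\to\Hom(B,E_0)$ is injective. It is the truncation of the quasi-smooth stack
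\[\Tot(\RHom(A,B)[1])\longrightarrow\M_\cF(b)\times S(v+b),\]
whose normal complex is $\RHom(B,E_0/A)$.

The object $E_0/A$ has class $a'=v+b$, so $\lambda(F,b-a')=L'$. For $b\neq0$ the stack $\M_\cF(b)$ is coacyclic, by Proposition~\ref{acyclic}. The dual of Lemma~\ref{stratum} gives
\[\RG(S,L'\otimes P^\vee)=\bigoplus_{m\geq0}\RG\big(\M_\cF(w),L'\otimes P^\vee\otimes\Sym^m\RHom(F,E_0)^\vee\big).\]
The $m$-th complex has weight $k-j+m$. For $j\leq k$, this is zero only when $j=k$ and $m=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $q:S\times X^k\to X^k$ be the projection. The objects $G_1\boxtimes\dots\boxtimes G_k$ generate the derived category of $X^k$. Testing against them, Theorem~\ref{BW}(i) and Proposition~\ref{kernel} show that pullback gives isomorphisms
\[\cV\cong Rq_*(L\otimes E^{\boxtimes k}),\qquad\cW\cong Rq_*(L'\otimes(F^\vee)^{\boxtimes k}).\]
Since $S$ is proper and quasi-smooth, $\cV$ and $\cW$ are perfect. It also follows that pullback identifies \eqref{kunneth} with $H^0(S\times S,\det\cK^{-1}\otimes\cK^{\otimes k})$. By Section~\ref{diagonal}, $\theta$ is defined on $S\times S$. This proves the existence and uniqueness of $\Theta$.

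Put
\[\cW'=Rq_*\big(L'\otimes(E^\vee[1])^{\boxtimes k}\big).\]
The triangle $E_0^\vee\to F^\vee\to E^\vee[1]$ gives a map $\partial:\cW\to\cW'$. Its cone is filtered by shifts of complexes $Rq_*(L'\otimes U_1\boxtimes\dots\boxtimes U_k)$, where each $U_i$ is $F^\vee$ or $E_0^\vee$, and at least one is $E_0^\vee$. These have fewer than $k$ factors $F^\vee$, so they vanish by Proposition~\ref{kernel}. Hence $\partial$ is an isomorphism.

By the relative form of \eqref{copair} with $G=E^{\boxtimes k}$, the class
\[\tau({\rm id}^{\otimes k})\in H^0\big(S\times S,\ \det\cK^{-1}\otimes(\RHom(E_1,E_2)[1])^{\otimes k}\big)=H^0(X^k,\cW'\otimes\cV)\]
induces an isomorphism $(\cW')^\vee\to\cV$.

It remains to compare this class with $\Theta$. In \eqref{tri}, the section $s$ is the image of $\alpha_2$. So the last map of \eqref{tri} factors as
\[\cK\longrightarrow C=\cone(s)\longrightarrow\RHom(E_1,E_2)[1].\]
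On the zero locus, the second map sends $e$ to $\pm f$, which is $\pm{\rm id}$ on $\Delta$. By Lemma~\ref{trace}(ii),
\[\tau({\rm id}^{\otimes k})=\pm c\,(\partial\otimes1)(\Theta).\]
If $c\neq0$, then $\Theta$ induces an isomorphism $\cW^\vee\to\cV$. If $c=0$, then $\cV$ and $\cW$ are zero, and the same conclusion holds.
\end{proof}

\section{Stable pairs on rational surfaces}\label{surfaces}

In this section we prove Theorem~\ref{existence}. By Serre duality, \eqref{adm} is a statement about how tensoring by $K$ moves phases. Write $\phi^+(E)$ for the largest phase of a Harder--Narasimhan factor of $E$.

\begin{lem}\label{twist}
There is a constant $C$, depending only on $X$ and $H$, with the following property. Let $g$ be the time-one flow of $\dot\vartheta=C|\sin\pi\vartheta|/t$. Then
\[\phi^+(E\otimes K)\leq g(\phi^+(E))\quad\text{for all }E\neq0.\]
If $H=-K$, the same holds for the flow of $\dot\vartheta=-(1-|\cos\pi\vartheta|)/(\pi t)$.
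\end{lem}
\begin{proof}
The phases of $E\otimes K$ for $\sigma_{D,t}$ are those of $E$ for $\sigma_{D-K,t}$. We follow the path $\sigma_{D-sK,t}$, $0\leq s\leq1$.

Let $A$ be stable at a point of the path, with $Z(A)=\rho e^{ia}$ and $0<a\leq\pi$. Let $(r,c,e)$ be its twisted Chern character, and put $h=H^2$ and $d=H\cdot c$. Then
\[td=\rho\sin a,\qquad e=ht^2r/2-\rho\cos a.\]
The Bogomolov inequalities for semistable objects \cite[Theorem 6.13]{MS} are
\[d^2\geq2hre,\qquad c^2-2re+C_0d^2\geq0,\]
where $C_0$ depends only on $X$ and $H$. The first says that $(ht^2r-\rho\cos a)^2\leq\rho^2$. Hence
\begin{equation}\label{rank}
ht^2r\cos a\geq-\rho\,|\cos a|\,(1-|\cos a|)\geq-\rho\sin^2a.
\end{equation}
Also $-2re=2r\rho\cos a-ht^2r^2\leq\rho^2/(ht^2)$. So the second inequality and the Hodge index theorem give $|K\cdot c|\leq C_1\rho/t$, with $C_1$ depending only on $X$ and $H$.

Along the path, $\dot Z(A)=-K\cdot c+it(K\cdot H)r$. Therefore
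\[\dot a=\frac{(K\cdot c)\sin a+t(K\cdot H)\,r\cos a}{\rho}\leq\Big(C_1+\frac{|K\cdot H|}{h}\Big)\frac{\sin a}{t},\]
where we used $K\cdot H<0$ and \eqref{rank}. If $H=-K$, then $K\cdot c=-d$, and the first inequality in \eqref{rank} gives $\dot a\leq-(1-|\cos a|)/t$.

Now fix $E$ and a parameter $s_0$. The finitely many stable factors of $E$ at $s_0$ remain stable for $s$ near $s_0$. So $\phi^+_s(E)$ is at most the largest of their phases, with equality at $s_0$. The upper right derivative of the continuous function $s\mapsto\phi_s^+(E)$ thus obeys the bounds above. The lemma follows by comparison with the differential equation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{existence}]
The map $g$ is increasing, fixes the integers, and commutes with adding $1$. For $t\geq1$ it satisfies $g(\vartheta)-\vartheta=O(|\sin\pi\vartheta|/t)$. We have
\[\Ext^i(E,E')^\vee=\Hom(E',E\otimes K[2-i]).\]
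So by Lemma~\ref{twist}, the first line of \eqref{adm} holds whenever
\begin{equation}\label{range}
g(\phi)\leq\psi\qquad\text{and}\qquad g(\psi)<\phi+1.
\end{equation}

For a class $a$ of positive rank with $\mu(a)>D\cdot H$,
\begin{equation}\label{asymp}
\pi\phi(a)=\frac{2(\mu(a)-D\cdot H)}{tH^2}+O(t^{-3}).
\end{equation}
For $t\gg0$, the sheaves $E_0\otimes K$, $E_0$ and $E_0\otimes K^{-1}$ are $\sigma$-semistable \cite{LQ}. By \eqref{asymp} their phases are strictly increasing. This gives the second line of \eqref{adm}, by Serre duality.

Since $0<\phi<1$, the value $\psi=1$ satisfies \eqref{range}. This proves (i).

In (ii), the differences $\phi-\phi(w)$ and $\phi(v)-\phi$ are bounded below by a positive multiple of $1/t$. This follows from \eqref{asymp}, and from $\phi(v)\to1/2$ when $\rk v=0$. On the other hand, $g$ moves $\phi$ and $\phi(w)$ by $O(t^{-2})$. So for $t\gg0$ and $\psi$ in the stated range,
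\[g(\phi)\leq\phi(v)\leq\psi,\qquad g(\psi)\leq g(\phi(w))+1<\phi+1.\]
This is \eqref{range}.

An object of class $v$ in $\cP[\phi,\phi(v)]$ is semistable. There are finitely many Harder--Narasimhan types of class $w$ in a slice, so an object of class $w$ in $\cP(\phi(w)-\epsilon,\phi]$ is semistable when $\epsilon$ is small. By (F4), these objects are the Gieseker semistable sheaves. This proves (ii).

Finally, let $H=-K$ and $\phi\notin\mathbb Z$. By the second part of Lemma~\ref{twist}, $\phi^+(F)\leq\phi$ implies $\phi^+(F\otimes K)<\phi$. Therefore
\[\Ext^{\geq2}\big(\cP(-\infty,\phi],\ \cP[\phi,\infty)\big)=0.\]
The first category contains $E_0$, $\cF$ and $\cT[-1]$. The second contains $E_0$, $\cT$ and $\cF[1]$. This gives \eqref{adm}, and shows that $\theta$ is defined on all of $\M_\cF(w)\times\M_\cT(v)$. By uniqueness, $\Theta=\theta$.
\end{proof}

\section{Examples}\label{examples}

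\subsection*{Gieseker moduli spaces}
In Theorem~\ref{existence}(ii), take $\rk v>0$, $k=0$ and $\psi=\phi(v)$, with $D-K/2$ a multiple of $H$. The stack of semistable sheaves is smooth, since $K\cdot H<0$. Suppose $L$ descends to the projective moduli space $M_H(v)$, as it does when every semistable sheaf is stable. Then
\[H^i(M_H(v),L)\cong H^i(S,L)\cong H^{-i}(\M_\cF(w),L')^\vee,\qquad\chi(M_H(v),L)=\deg[S]^{\rm vir}.\]
So the higher cohomology of $L$ comes from the derived structure of $\M_\cF(w)$, and vanishes if that stack is classical. It also vanishes if $S$ is finite for one choice of $E_0$. In that case, restriction to $S$ is an isomorphism on theta functions, even if $S$ is not reduced.

\subsection*{Pl\"ucker degrees}
In Theorem~\ref{BW}(ii), take all $m_i=1$, and let $\xi_i=E_x$ be the derived fiber of $E$ at a point $x\in X$. Together with Theorem~\ref{main}, this gives
\[\rk\cV=\rk\cW=\int_{[S]^{\rm vir}}c_1(E_x)^k.\]
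For $E_0=\oo_X^{\oplus n}$, the class $c_1(E_x)$ extends the pullback of the Pl\"ucker class under evaluation at $x$. The formula is the analogue for surfaces of the relation between ranks of conformal blocks and the quantum cohomology of Grassmannians.

\subsection*{One point}
Let $X=\mathbb P^2$ and $E_0=\oo_X$, and let $v$ be the class of a point, so that $k=1$. The truncation of $S$ is $X$, and the obstruction bundle is $K^{-1}$. So $\oo_S$ has cohomology sheaves $\oo_X$ and $K$, in degrees $0$ and $-1$. The line bundle $L$ is trivial on the truncation. Theorem~\ref{BW}(i) gives $\RG(S,L)=0$, in agreement with $\chi(\oo_X)-\chi(K)=0$. On the classical space the vanishing would be false. The complex $\cV$ has the same two cohomology sheaves as $\oo_S$, so $\cV$ need not be a sheaf.

\subsection*{Threefolds}
Let $X=\mathbb P^3$, and let $v$ be a class of sheaves of positive dimension. For semistable $E,E'$ with the reduced Hilbert polynomial of $v$,
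\[\Ext^3(E,E')^\vee=\Hom(E',E(-4))=0.\]
So Theorem~\ref{BW} applies to every sheaf $E_0$ with a two-term resolution by sums of sufficiently negative line bundles. The descendent invariants of these spaces of stable pairs are supertraces on the cohomology of the stack of semistable sheaves.

\begin{thebibliography}{BLMNPS}

\bibitem[Abe]{Abe} T. Abe, \emph{Deformation of rank 2 quasi-bundles and some strange dualities for rational surfaces}, Duke Math. J. 155 (2010).
\bibitem[AHLH]{AHLH} J. Alper, D. Halpern-Leistner, J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).
\bibitem[AHR]{AHR} J. Alper, J. Hall, D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).
\bibitem[Bel]{Bel} P. Belkale, \emph{The strange duality conjecture for generic curves}, J. Amer. Math. Soc. 21 (2008).
\bibitem[BGJ]{BGJ} A. Bertram, T. Goller, D. Johnson, \emph{Le Potier's strange duality, quot schemes, and multiple point formulas for del Pezzo surfaces}, arXiv:1610.04185.
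\bibitem[BLMNPS]{BLMNPS} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry, P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).
\bibitem[Dan]{Dan} G. Danila, \emph{R\'esultats sur la conjecture de dualit\'e \'etrange sur le plan projectif}, Bull. Soc. Math. France 130 (2002).
\bibitem[DG]{DG} V. Drinfeld, D. Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013).
\bibitem[ES]{ES} G. Ellingsrud, S. A. Str\o mme, \emph{Towards the Chow ring of the Hilbert scheme of $\mathbb P^2$}, J. Reine Angew. Math. 441 (1993).
\bibitem[FG]{FG} B. Fantechi, L. G\"ottsche, \emph{Riemann--Roch theorems and elliptic genus for virtually smooth schemes}, Geom. Topol. 14 (2010).
\bibitem[GL]{GL} T. Goller, Y. Lin, \emph{Rank-one sheaves and stable pairs on surfaces}, arXiv:1907.05180.
\bibitem[GLS]{GLS} A. Gautam, F. Lin, S. Sinha, \emph{A Borel--Weil--Bott theorem for Quot schemes on $\mathbb P^1$}, arXiv:2511.03519.
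\bibitem[GM]{GM} L. G\"ottsche, A. Mellit, \emph{Refined Verlinde and Segre formula for Hilbert schemes}, arXiv:2210.01059.
\bibitem[GR]{GR} D. Gaitsgory, N. Rozenblyum, \emph{A study in derived algebraic geometry, Vol. II}, Amer. Math. Soc., 2017.
\bibitem[GY]{GY} L. G\"ottsche, Y. Yuan, \emph{Generating functions for K-theoretic Donaldson invariants and Le Potier's strange duality}, arXiv:1512.06648.
\bibitem[HL]{HL} D. Halpern-Leistner, \emph{A categorical perspective on non-abelian localization}, arXiv:2509.24009.
\bibitem[Kha]{Kha} A. Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.
\bibitem[Lin]{Lin} Y. Lin, \emph{Moduli spaces of stable pairs}, Pacific J. Math. 294 (2018).
\bibitem[LP]{LP} J. Le Potier, \emph{Dualit\'e \'etrange sur les surfaces}, preprint, 2005.
\bibitem[LQ]{LQ} J. Lo, Z. Qin, \emph{Mini-walls for Bridgeland stability conditions on the derived category of sheaves over surfaces}, Asian J. Math. 18 (2014).
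\bibitem[Mar]{Mar} C. Martinez, \emph{Duality, Bridgeland wall-crossing and flips of secant varieties}, Internat. J. Math. 28 (2017).
\bibitem[McN]{McN} K. McGerty, T. Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. 212 (2018).
\bibitem[MN]{MN} A. Marian, A. Negu\c t, \emph{Derived categories of Quot schemes on smooth curves and tautological bundles}, arXiv:2411.08695.
\bibitem[MO]{MO} A. Marian, D. Oprea, \emph{The level-rank duality for non-abelian theta functions}, Invent. Math. 168 (2007).
\bibitem[MOS]{MOS} A. Marian, D. Oprea, S. Sam, \emph{On the cohomology of tautological bundles over Quot schemes of curves}, arXiv:2211.03901.
\bibitem[MS]{MS} E. Macr\`i, B. Schmidt, \emph{Lectures on Bridgeland stability}, in Moduli of Curves, Springer, 2017.
\bibitem[NT]{NT} T. Nakanishi, A. Tsuchiya, \emph{Level-rank duality of WZW models in conformal field theory}, Comm. Math. Phys. 144 (1992).
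\bibitem[Orl]{Orl} D. Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Izv. Ross. Akad. Nauk Ser. Mat. 56 (1992).
\bibitem[Oud]{Oud} R. Oudompheng, \emph{Rank-level duality of conformal blocks of ${\rm GL}_n$ and ${\rm SL}_n$}, arXiv:0805.1738.
\bibitem[PT]{PT} D. Piyaratne, Y. Toda, \emph{Moduli of Bridgeland semistable objects on 3-folds and Donaldson--Thomas invariants}, J. Reine Angew. Math. 747 (2019).
\bibitem[Rot]{Rot} F. Rota, \emph{Some Quot schemes in tilted hearts and moduli spaces of stable pairs}, arXiv:2005.02202.
\bibitem[SS]{SS} G. Scheja, U. Storch, \emph{\"Uber Spurfunktionen bei vollst\"andigen Durchschnitten}, J. Reine Angew. Math. 278/279 (1975).
\bibitem[STV]{STV} T. Sch\"urg, B. To\"en, G. Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).
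\bibitem[Tel]{Tel} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).
\bibitem[Tod]{Tod} Y. Toda, \emph{Moduli stacks and invariants of semistable objects on K3 surfaces}, Adv. Math. 217 (2008).
\bibitem[TV]{TV} B. To\"en, M. Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007).
\bibitem[Wan]{Wan} M. Wandel, \emph{Moduli spaces of semistable pairs in Donaldson--Thomas theory}, Manuscripta Math. 147 (2015).
\bibitem[Yua]{Yua} Y. Yuan, \emph{Strange duality on $\mathbb P^2$ via quiver representations}, arXiv:1807.09172.

\end{thebibliography}
\end{document}
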